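\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,mathtools,esint}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\title[Isotropic conductivities cannot cloak]{Isotropic conductivities cannot cloak an inclusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand*{\R}{\mathbb{R}}
\newcommand*{\eps}{\varepsilon}
\newcommand{\abs}[1]{\left\lvert #1 \right\rvert}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\newcommand{\ip}[2]{\left\langle#1,#2\right\rangle}
\newcommand{\der}{\,\mathrm{d}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\BMO}{BMO}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
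\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We show that a measurable scalar conductivity which is bounded away from zero and infinity cannot make an inclusion invisible to boundary measurements, in any dimension $n\geq2$.
No regularity, sign condition or smallness is assumed.
The result extends to unbounded conductivities with $\sigma\in L^r$ and $1/\sigma\in L^s$, where $r,s>1$ and $1/r+1/s<2/(n-1)$.
We use a determinant version of the enclosure method, which also gives an asymptotic lower bound for the signal of the inclusion that is independent of the coating.
Further, for the $p$-conductivity equation with $p\neq2$ we prove that a constant conductivity is determined among measurable conductivities of small mean oscillation.
\end{abstract}

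\maketitle

\section{Introduction}

We consider boundary measurements for the equation
\begin{equation}
\label{eq:pde}
\dive(\sigma\abs{\nabla u}^{p-2}\nabla u)=0
\end{equation}
in a bounded Lipschitz domain $\Omega\subset\R^n$, $n\geq2$, when the conductivity~$\sigma$ is only measurable.
Here~$u$ is an electric potential and $-\sigma\abs{\nabla u}^{p-2}\nabla u$ is the current.
Our main interest is in $p=2$, which corresponds to Ohm's law and to Calder\'on's problem~\cite{Calderon}.
In that case~$\sigma$ may also be a matrix, and the medium is called isotropic if~$\sigma$ is scalar.

An object in~$\Omega$ is perfectly cloaked if the surrounding material makes all boundary measurements agree with those of a body that contains nothing.
The cloaks of transformation optics achieve this with anisotropic materials.
It is natural to ask whether an ordinary isotropic material, arranged in a sufficiently complicated way, could do the same.

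For regular conductivities this is excluded by the uniqueness theorems for Calder\'on's problem.
For measurable conductivities in dimensions $n\geq3$ that argument is not available, because uniqueness has recently been shown to fail~\cite{OpenAI,CJLT}.
Our goal is to prove that isotropic cloaking is impossible nevertheless.
We fix the setting in section~\ref{sec:direct-intro}, review earlier work in section~\ref{sec:old} and state the results in section~\ref{sec:new}.

\subsection{The direct problem}
\label{sec:direct-intro}

Let $p=2$.
Following Brander, Ilmavirta and Kar~\cite{BIK}, we regard an insulating inclusion~$D_0$ and a superconductive inclusion~$D_\infty$ as the sets where~$\sigma$ equals~$0$ and~$\infty$, and we define solutions by minimizing the energy in all of~$\Omega$.
We write $D=D_0\cup D_\infty$.

\begin{definition}
\label{def:admissible}
A conductivity~$\sigma$ is \emph{admissible} if the following hold.
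\begin{itemize}
\item The sets~$D_0$ and~$D_\infty$ are open and possibly empty, and their closures are disjoint subsets of~$\Omega$.
\item The set~$D_0$ has $C^\infty$ boundary, $\Omega\setminus\bar D_0$ is connected, and~$D_\infty$ has finitely many components.
\item On $\Omega\setminus D$ the conductivity is a measurable field of symmetric positive definite matrices with $\abs{\sigma}\in L^r$ and $\abs{\sigma^{-1}}\in L^s$, where $1<r,s\leq\infty$ and
\begin{equation}
\label{eq:rs}
\frac1r+\frac1s<\frac2{n-1}.
\end{equation}
\end{itemize}
\end{definition}

Condition~\eqref{eq:rs} holds whenever~$\sigma$ is bounded away from zero and infinity outside~$D$.
Let~$X_\sigma$ be the space of functions $u\in W^{1,1}(\Omega)$ with $\nabla u=0$ in~$D_\infty$ and
\begin{equation}
E_\sigma(u)=\int_{\Omega\setminus D}\sigma\nabla u\cdot\nabla u\der x<\infty.
\end{equation}
We take boundary values from $\Lip=W^{1,\infty}(\Omega)$.

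\begin{proposition}
\label{prop:direct}
Let~$\sigma$ be admissible and $f\in\Lip$.
Then~$E_\sigma$ has a minimizer~$u_f$ in $X_\sigma\cap(f+W^{1,1}_0(\Omega))$.
Outside~$D_0$ it is unique and depends linearly on~$f$.
For $g\in\Lip$ the number
\begin{equation}
\label{eq:dn}
\ip{\Lambda_\sigma f}{g}=\int_{\Omega\setminus D}\sigma\nabla u_f\cdot\nabla\bar g\der x
\end{equation}
is the same for all $\bar g\in X_\sigma\cap(g+W^{1,1}_0(\Omega))$.
\end{proposition}

The proof is in section~\ref{sec:direct}.
Equation~\eqref{eq:dn} defines the Dirichlet-to-Neumann map (DN map).

We call a measurable set~$Z$ with $D\subset Z\subset\Omega$ \emph{hidden} if, for every~$f$, we have $\nabla u_f=0$ almost everywhere in $Z\setminus D_0$.
The set~$D$ is always hidden.
A set on which the conductivity can be lowered without changing the DN map can be added to it, see lemma~\ref{lma:hidden}.

For $p\neq2$ we only consider scalar conductivities bounded away from zero and infinity in all of~$\Omega$.
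We use the non-linear DN map~$\Lambda_{\sigma,p}$ of~\cite{SZ} only through the identity
\begin{equation}
\label{eq:dn-p}
\ip{\Lambda_{\sigma,p}f}{f}=\min_{u\in f+W^{1,p}_0(\Omega)}\int_\Omega\sigma\abs{\nabla u}^p\der x.
\end{equation}

\subsection{Known results}
\label{sec:old}

We begin with $p=2$.
In the plane the DN map determines every measurable scalar conductivity bounded away from zero and infinity~\cite{AP}, and also a class of degenerate ones~\cite{ALP}.
For $n\geq3$ uniqueness holds for smooth~\cite{SU} and Lipschitz~\cite{CR} conductivities.
Recent preprints reach bounded $W^{1,2}$ conductivities and H\"older conductivities with a large enough exponent~\cite{CJLT,Liu}.
On the other hand, there are distinct bounded measurable scalar conductivities with the same DN map when $n=3$~\cite{OpenAI}, and in fact for all $n\geq3$~\cite{CJLT}.
These examples do not decide whether an object can be cloaked.

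Greenleaf, Lassas and Uhlmann~\cite{GLU} constructed perfect cloaks from singular anisotropic conductivities, and regularized versions were analysed in~\cite{KSVW}.
Isotropic materials can approximate such cloaks to any accuracy~\cite{GKLU}.
Layered isotropic coatings can also cancel finitely many polarization tensors of an object~\cite{AKLL,DLT}.

The enclosure method of Ikehata~\cite{Ikehata} detects inclusions by testing the DN map with exponential solutions and using energy inequalities.
It was applied to superconductive and insulating inclusions in~\cite{BIK}, and to measurable perturbations of one sign in~\cite{BHKS}.
In these works the background is known and the perturbation has a definite sign.
Both assumptions fail for a cloak, whose coating is designed to cancel the effect of the inclusion.
We know of no earlier result which excludes a measurable isotropic cloak when $n\geq3$.

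The inverse problem for $p\neq2$ is due to Salo and Zhong~\cite{SZ}.
Guo, Kar and Salo~\cite{GKS} treated ordered conductivities.
C\^arstea and Feizmohammadi~\cite{CF} linearized the equation at a solution without critical points and obtained uniqueness for smooth conductivities in the plane.
Lin and Lin~\cite{LL} derived a rigidity result in higher dimensions from rigidity theorems for the anisotropic linear problem.
Uniqueness for smooth conductivities with $n\geq3$ is proved in~\cite{pSmooth}.

\subsection{New results}
\label{sec:new}

Throughout the article $\gamma\in C^1(\bar\Omega)$ is a positive scalar conductivity without inclusions.
It represents the empty body, and the reader may think of $\gamma=1$.

\begin{theorem}
\label{thm:no-cloak}
Let $n\geq2$ and let~$\sigma$ be an admissible scalar conductivity with $\Lambda_\sigma=\Lambda_\gamma$.
Then $D_0=D_\infty=\emptyset$, and every hidden set has measure zero.
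If~$\tilde\sigma$ is another admissible scalar conductivity with $\Lambda_{\tilde\sigma}=\Lambda_\gamma$, and if $\tilde\sigma\geq\sigma$ or $\tilde\sigma\leq\sigma$, then $\tilde\sigma=\sigma$ almost everywhere.
\end{theorem}

Thus an isotropic coating cannot conceal a cavity or a perfect conductor, even if it is designed for that one object.
Nor can it conceal a region of positive measure for two different constant values of the conductivity in that region.

We deduce this from a quantitative statement which also covers anisotropic media.
Let~$\alpha_k$ be the infimum of those $\eps>0$ for which there is a subspace $Y\subset\Lip$ of codimension at most~$k$ with
\begin{equation}
\label{eq:alpha}
\abs{\ip{(\Lambda_\sigma-\Lambda_\gamma)f}{g}}\leq\eps\norm{f}_{\Lip}\norm{g}_{\Lip}
\quad\text{for all $f\in Y$ and $g\in\Lip$.}
\end{equation}
If~$\sigma$ is bounded outside~$D$, then~$\alpha_k$ is at most a constant times the $(k+1)$th singular value of $\Lambda_\sigma-\Lambda_\gamma\colon H^{1/2}(\partial\Omega)\to H^{-1/2}(\partial\Omega)$.
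We put
\begin{equation}
m=n-1,\qquad
c_m=\frac{\abs{B^m}}{(2\pi)^m},\qquad
K(A,\rho)=\frac{(A\rho\cdot\rho)^{n/2}}{\sqrt{\det A}},
\end{equation}
where~$B^m$ is the unit ball of~$\R^m$.
If~$A$ is scalar, then $K(A,\rho)=\abs{\rho}^n$.

\begin{theorem}
\label{thm:quantitative}
Let~$\sigma$ be admissible, let~$Z$ be hidden, and let~$L_\rho$ be the width of~$\Omega$ in the direction of a unit vector~$\rho$.
If
\begin{equation}
\Delta\coloneqq\abs{\Omega}-\int_{\Omega\setminus Z}K(\sigma(x),\rho)\der x>0,
\end{equation}
then
\begin{equation}
\label{eq:quantitative}
\limsup_{k\to\infty}\frac{\log(1/\alpha_k)}{k^{1/m}}
\leq
2\left(\frac{nL_\rho^n}{c_m\Delta}\right)^{1/m}.
\end{equation}
\end{theorem}

For scalar~$\sigma$ we have $\Delta=\abs{Z}$.
Hence, whatever the isotropic coating is,
\begin{equation}
\label{eq:signal}
\alpha_k\geq\exp\left(-C_n\left(k(\diam\Omega)^n/\abs{Z}\right)^{1/(n-1)}\right)
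\end{equation}
for all large~$k$.
In particular $\Lambda_\sigma-\Lambda_\gamma$ has infinite rank.
The power of~$k$ is optimal, as one sees by separating variables for two concentric balls.
How large~$k$ has to be depends on the coating, so there is no conflict with the approximate cloaks of~\cite{GKLU}.

\begin{corollary}
\label{cor:anisotropy}
Let~$\sigma$ be admissible, let~$Z$ be hidden, and suppose $\Lambda_\sigma=\Lambda_{A_0}$ for a constant symmetric positive definite matrix~$A_0$.
Then
\begin{equation}
\label{eq:volume}
\int_{\Omega\setminus Z}K(\sigma(x),\rho)\der x\geq\abs{\Omega}K(A_0,\rho)
\quad\text{for all }\rho\in\R^n.
\end{equation}
In particular:
\begin{enumerate}[(i)]
\item If $A_0=I$ and the ratio of the extreme eigenvalues of~$\sigma$ is at most~$\Theta$ on $\Omega\setminus Z$, then $\Theta\geq(\abs{\Omega}/\abs{\Omega\setminus Z})^{2/(n-1)}$.
\item If~$\sigma$ is scalar, then so is~$A_0$.
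\end{enumerate}
\end{corollary}

Part~(i) says that a thin cloak has to be strongly anisotropic.
Part~(ii) extends to all dimensions a planar example of Alessandrini and Rondi, which is recalled in~\cite[section~1]{OpenAI}.

When $p\neq2$, the linearized equation is anisotropic in the direction of the electric field.
Inequality~\eqref{eq:volume} then determines this direction, and we recover the conductivity itself.

\begin{theorem}
\label{thm:p}
Let $n\geq2$, $1<p<\infty$, $p\neq2$ and $M>1$.
There is $\eps=\eps(n,p,M)>0$ with the following property.
Suppose $\sigma\colon\Omega\to[1/M,M]$ is measurable and its extension by~$1$ satisfies $\norm{\sigma}_{\BMO(\R^n)}\leq\eps$.
If $\Lambda_{\sigma,p}=\Lambda_{1,p}$, then $\sigma=1$ almost everywhere.
\end{theorem}

This applies to every measurable~$\sigma$ that is uniformly close to~$1$, with no sign condition on $\sigma-1$.
We have not been able to remove the smallness assumption.
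We also do not claim that $\sigma=\gamma$ in theorem~\ref{thm:no-cloak}.

\section{Detecting coated inclusions for $p=2$}
\label{sec:linear}

As in the enclosure method of~\cite{Ikehata,BIK}, we use solutions that grow exponentially in a direction~$\rho$ and we estimate their energies.
A single solution is not enough, since the coating may cancel the signal.
We therefore take many solutions at once and follow the determinant of their energy matrix as a hyperplane moves across~$\Omega$.
Its logarithmic derivative is bounded from below by eigenvalues on the hyperplane.
To leading order these eigenvalues do not depend on a scalar conductivity, but they increase if a part of the hyperplane is hidden.

Comparing such a determinant with the eigenvalues of a cross-section is an idea of Li and Wang~\cite{LW}, who used it to count entire solutions of polynomial growth; see also~\cite{CM}.
Here we need the exact asymptotic constant, and a matching upper bound that comes from the boundary data.

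We fix the following notation for the whole section.
Let~$\sigma$, $Z$ and~$\rho$ be as in theorem~\ref{thm:quantitative}.
Choose coordinates $x=(x',t)\in\R^m\times\R$ with $\rho=e_n$, a number $L>L_\rho$ and an open cube $\omega\subset\R^m$ so that $\bar\Omega\subset\omega\times(0,L)$.
Put $\mathcal C_t=\omega\times(-\infty,t)$.
We extend~$\gamma$ to a positive~$C^1$ function that equals~$1$ outside a compact subset of $\omega\times(0,L)$, and we set $\sigma=\gamma$ outside~$\Omega$.

Let $\phi_1,\phi_2,\dots$ be orthonormal Dirichlet eigenfunctions of the Laplacian on~$\omega$, with eigenvalues $\kappa_1^2\leq\kappa_2^2\leq\dots$.
Then
\begin{equation}
\label{eq:kappa}
\kappa_j=(1+o(1))\left(\frac{j}{c_m\abs{\omega}}\right)^{1/m}.
\end{equation}
Let~$V_N$ be the $N$-dimensional space of solutions $v\in H^1(\mathcal C_L)$ of $\dive(\gamma\nabla v)=0$ that vanish on the lateral boundary and satisfy $v(\cdot,L)\in\operatorname{span}(\phi_1,\dots,\phi_N)$.
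For $\gamma=1$ it is spanned by the exponentials $e^{\kappa_jt}\phi_j(x')$.
Elliptic regularity and odd reflection give $v\in H^2(\mathcal C_L)$, and~$v$ is Lipschitz on~$\bar\Omega$.

To each $v\in V_N$ we associate the function~$u$ that equals~$u_v$ in~$\Omega$ and~$v$ outside~$\Omega$.
For $0\leq t\leq L$ we define quadratic forms on~$V_N$ by
\begin{equation}
G_\gamma(t)[v]=\int_{\mathcal C_t}\gamma\abs{\nabla v}^2\der x,
\qquad
G_\sigma(t)[v]=\int_{\mathcal C_t\setminus D}\sigma\nabla u\cdot\nabla u\der x.
\end{equation}
They are absolutely continuous and non-decreasing in~$t$.
They coincide at $t=0$, and we call this common form~$G_0$.
It is positive definite by unique continuation for the~$C^1$ coefficient~$\gamma$~\cite{GL}.
At the other end
\begin{equation}
\label{eq:top}
G_\sigma(L)[v]=G_\gamma(L)[v]+\ip{(\Lambda_\sigma-\Lambda_\gamma)v}{v}.
\end{equation}

\begin{definition}[Indicator function]
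For a subspace $V\subset V_N$ we set
\begin{equation}
I_\sigma(V)=\log\frac{\det G_\sigma(L)|_V}{\det G_0|_V},
\qquad
I_\gamma(V)=\log\frac{\det G_\gamma(L)|_V}{\det G_0|_V}.
\end{equation}
\end{definition}

These numbers do not depend on the basis of~$V$.
By~\eqref{eq:top} they are determined by~$\gamma$ and~$\Lambda_\sigma$.

\subsection{Integral inequalities}

Outside~$Z$ we let $a=\sigma_{nn}$, and we let~$S$ be the $m\times m$ matrix with entries $\sigma_{ij}-\sigma_{in}\sigma_{jn}/a$.
Then
\begin{equation}
\label{eq:schur}
\sigma\xi\cdot\xi=S\xi'\cdot\xi'+\frac{(\sigma\xi\cdot e_n)^2}{a},
\qquad
\frac{a^{m/2}}{\sqrt{\det S}}=K(\sigma,e_n),
\end{equation}
and~$S^{-1}$ is the upper left block of~$\sigma^{-1}$.
On $Z\setminus D_0$ we put $a=0$ and $S=I$.

Let $\omega_t=\{x'\in\omega;(x',t)\notin\bar D_0\}$.
We may assume that $r,s<\infty$.
Put $q=2s/(s+1)>1$ and $r'=r/(r-1)$.
Condition~\eqref{eq:rs} says that $1/q-1/(2r')<1/m$, so the embedding
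\begin{equation}
\label{eq:embedding}
W^{1,q}(U)\subset L^{2r'}(U)
\end{equation}
is compact for every bounded Lipschitz open set $U\subset\R^m$.

By the theorems of Sard and Fubini the following hold for almost every $t\in(0,L)$.
The set~$\omega_t$ is Lipschitz, $a\in L^r(\omega_t)$ and $\abs{S^{-1}}\in L^s(\omega_t)$.
For all~$N$ and all $v\in V_N$, the function $u(\cdot,t)$ is in $W^{1,1}(\omega_t)$ and $S\nabla'u\cdot\nabla'u$ is integrable on~$\omega_t$.
H\"older's inequality and~\eqref{eq:embedding} then give $u(\cdot,t)\in L^{2r'}(\omega_t)$.
Thus we can define, for almost every~$t$, the quadratic form
\begin{equation}
F(t)[v]=\int_{\{x'\in\omega;(x',t)\notin D\}}u\,\sigma\nabla u\cdot e_n\der x'.
\end{equation}

\begin{lemma}
\label{lma:integral}
\begin{enumerate}[(i)]
\item For almost every $t\in(0,L)$, all $v\in V_N$ and all $\lambda>0$ we have
\begin{equation}
G_\sigma'(t)[v]-2\lambda F(t)[v]
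\geq
\int_{\omega_t}\left(S\nabla'u\cdot\nabla'u-\lambda^2au^2\right)\der x'.
\end{equation}
\item Suppose $u=0$ in~$D_\infty$ and the inequality in~\eqref{eq:alpha} holds for $f=v$ and all~$g$.
Then
\begin{equation}
\int_0^L\abs{G_\sigma(t)[v]-F(t)[v]}\der t\leq C\eps\norm{v}_{\Lip}^2,
\end{equation}
where~$C$ depends only on~$L$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) On $Z\setminus D_0$ all the integrands vanish, since $\nabla u=0$ and $a=0$ there.
Outside~$Z$ we use~\eqref{eq:schur} and the inequality $J^2/a-2\lambda uJ\geq-\lambda^2au^2$ with $J=\sigma\nabla u\cdot e_n$.

(ii) Let~$T_j$ be the set of $t\in(0,L)$ for which the integral of~$\sigma_{nn}u^2$ over $\{x'\in\omega;(x',t)\notin D\}$ is at most~$j$.
These sets increase to a set of full measure.
Let~$\psi$ be the sign of $G_\sigma(t)[v]-F(t)[v]$ on~$T_j$ and zero elsewhere, and put $\chi(t)=\int_t^L\psi$.

The function~$\chi u$ vanishes in~$D_\infty$ and has finite energy, and $\chi u-\chi v\in W^{1,1}_0(\Omega)$.
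Hence~\eqref{eq:dn} gives
\begin{equation}
\int_{\Omega\setminus D}\sigma\nabla u\cdot\nabla(\chi u)\der x=\ip{\Lambda_\sigma v}{\chi v}.
\end{equation}
Since $\chi v\in H^1_0(\mathcal C_L)$, the equation for~$v$ gives
\begin{equation}
\int_{\mathcal C_L\setminus\Omega}\gamma\nabla v\cdot\nabla(\chi v)\der x=-\ip{\Lambda_\gamma v}{\chi v}.
\end{equation}
We add these identities and use $\chi'=-\psi$ and Fubini's theorem.
The result is
\begin{equation}
\int_{T_j}\abs{G_\sigma(t)[v]-F(t)[v]}\der t=\ip{(\Lambda_\sigma-\Lambda_\gamma)v}{\chi v}.
\end{equation}
As $\norm{\chi v}_{\Lip}\leq C\norm{v}_{\Lip}$, the claim follows by letting $j\to\infty$.
\end{proof}

\subsection{An eigenvalue estimate on a hyperplane}

We need the upper bound in Weyl's law for measurable coefficients.
Results of this kind, and the subdivision in step~1 below, are due to Birman and Solomyak~\cite{BS}.
We include a proof of the version we use.
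Working on hyperplanes is what puts $n-1$ instead of~$n$ in~\eqref{eq:rs}; the same gain is used by Bella and Sch\"affner~\cite{BeS}.

Let $\ind(U,S,a)$ denote the supremum of the dimensions of subspaces on which the form
\begin{equation}
\int_U\left(S\nabla\varphi\cdot\nabla\varphi-a\varphi^2\right),
\qquad
\varphi\in W^{1,1}(U),\quad\int_US\nabla\varphi\cdot\nabla\varphi<\infty,
\end{equation}
is negative definite.
We will use the elementary fact that this index is subadditive under sums of forms.

\begin{lemma}
\label{lma:weyl}
Let $U\subset\R^m$ be a bounded Lipschitz open set.
Let $0\leq a\in L^r(U)$, and let~$S$ be measurable, symmetric and positive definite with $\abs{S^{-1}}\in L^s(U)$.
Suppose $1<r,s<\infty$ and $\theta\coloneqq1/r+1/s<2/m$.
Then
\begin{equation}
\limsup_{\lambda\to\infty}\lambda^{-m}\ind(U,S,\lambda^2a)\leq c_m\int_U\frac{a^{m/2}}{\sqrt{\det S}}.
\end{equation}
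\end{lemma}

\begin{proof}
Put $g=1+a^r+\abs{S^{-1}}^s\in L^1(U)$ and fix $R\geq1$.

\textbf{Step 1.}
We show that every cube $Q\subset U$ of side at most $R/\lambda$ satisfies
\begin{equation}
\label{eq:crude}
\ind(Q,S,\lambda^2a)\leq C_R\fint_Qg.
\end{equation}
If~$\varphi$ has mean zero on a cube~$Q'$ of side~$l$, the H\"older and Sobolev--Poincar\'e inequalities give
\begin{equation}
\int_{Q'}a\varphi^2\leq C_0l^2\left(\fint_{Q'}g\right)^\theta\int_{Q'}S\nabla\varphi\cdot\nabla\varphi.
\end{equation}
Starting from~$Q$, we divide a cube into~$2^m$ equal cubes whenever $C_0\lambda^2l^2(\fint_{Q'}g)^\theta>1$.
A cube of generation~$j$ is divided only if $\fint_{Q'}g\geq c_R2^{2j/\theta}$.
So at most $C_R2^{j(m-2/\theta)}\fint_Qg$ cubes of that generation are divided.
Since $m<2/\theta$, the process stops and produces at most $C_R\fint_Qg$ cubes.
The form is non-negative on functions with mean zero on each of them, which proves~\eqref{eq:crude}.

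\textbf{Step 2.}
Let $n_R(x)$ be the number of Neumann eigenvalues not exceeding~$a(x)$ of the constant coefficient operator $-\dive(S(x)\nabla)$ on $(0,R)^m$.
Suppose~$x$ is a Lebesgue point of~$a$ in~$L^r$ and of~$S^{-1}$ in~$L^s$.
We show that cubes $Q_\lambda\ni x$ of side $R/\lambda$ satisfy
\begin{equation}
\label{eq:blow-up}
\limsup_{\lambda\to\infty}\ind(Q_\lambda,S,\lambda^2a)\leq n_R(x).
\end{equation}
After rescaling to $(0,R)^m$ we have coefficients with $a_\lambda\to a(x)$ in~$L^r$ and $S_\lambda^{-1}\to S(x)^{-1}$ in~$L^s$.
Suppose that along a sequence the rescaled forms are negative on spaces of dimension~$k$.
On these spaces $\norm{\nabla\varphi}_{L^q}\leq C\norm{\varphi}_{L^{2r'}}$.
By the compactness of~\eqref{eq:embedding} this implies $\norm{\varphi}_{W^{1,q}}\leq C\norm{\varphi}_{L^2}$.

Along a subsequence, $L^2$-orthonormal bases of these spaces therefore converge weakly in~$W^{1,q}$ and strongly in~$L^{2r'}$.
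Every~$\varphi$ in the $k$-dimensional limit space satisfies
\begin{equation}
\int\left(2Y\cdot\nabla\varphi-S(x)^{-1}Y\cdot Y\right)\leq a(x)\int\varphi^2
\end{equation}
for all bounded vector fields~$Y$, since the corresponding inequality holds before the limit.
Taking the supremum over~$Y$ gives $\int S(x)\nabla\varphi\cdot\nabla\varphi\leq a(x)\int\varphi^2$.
Hence $k\leq n_R(x)$.

\textbf{Step 3.}
Suppose~$a$ vanishes outside a compact set $P\subset U$.
Take a grid of side $R/\lambda$ and let $Q_\lambda(x)$ be the cube containing~$x$.
For large~$\lambda$ the union~$P_\lambda$ of the cubes that meet~$P$ lies in~$U$, and subadditivity gives
\begin{equation}
\lambda^{-m}\ind(U,S,\lambda^2a)\leq R^{-m}\int_{P_\lambda}\ind(Q_\lambda(x),S,\lambda^2a)\der x.
\end{equation}
The integrands are uniformly integrable by~\eqref{eq:crude}.
By~\eqref{eq:blow-up} the upper limit of the right-hand side is at most $\int_UR^{-m}n_R$.
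Weyl's law for constant coefficients gives $R^{-m}n_R\to c_ma^{m/2}(\det S)^{-1/2}$ as $R\to\infty$.
Moreover $R^{-m}n_R\leq C(1+a\abs{S^{-1}})^{m/2}\leq Cg$, so dominated convergence proves the claim in this case.

\textbf{Step 4.}
For general~$a$, take $0<\eps<1$ and let~$P$ consist of the points of~$U$ at distance at least~$\delta$ from~$\partial U$.
Then
\begin{equation}
\ind(U,S,\lambda^2a)\leq\ind(U,(1-\eps)S,\lambda^2a1_P)+\ind(U,\eps S,\lambda^2a1_{U\setminus P}).
\end{equation}
Step~3 applies to the first term.
For the second, cover~$U$ by finitely many open subsets which are bi-Lipschitz images of a cube.
Pull the form back to each of these cubes, divide it into cubes of side comparable to $1/\lambda$, and use~\eqref{eq:crude}.
Only the cubes whose images meet $U\setminus P$ contribute.
Thus the upper limit of~$\lambda^{-m}$ times the second term is at most $C_\eps\int_{U\setminus P}g$, with~$C_\eps$ independent of~$\delta$.
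We let $\delta\to0$ and then $\eps\to0$.
\end{proof}

\subsection{The enclosure method}

We now bound the indicator function from both sides.
The lower bound involves the weighted area
\begin{equation}
W(t)=\int_{\omega_t}\frac{a^{m/2}}{\sqrt{\det S}}\der x'>0.
\end{equation}
Since~$\sigma$ is scalar outside~$\Omega$, equation~\eqref{eq:schur} gives
\begin{equation}
\label{eq:W}
\int_0^LW(t)\der t=L\abs{\omega}-\Delta.
\end{equation}

\begin{proposition}[Lower bound for the indicator function]
\label{prop:lower}
Let $V^{(k)}\subset V_{N_k}$ be subspaces of dimensions $d_k\to\infty$.
Suppose that~\eqref{eq:alpha} holds with $\eps=\eps_k$ for all $f\in V^{(k)}$, and that
\begin{equation}
\label{eq:eta}
\eps_k\norm{v}_{\Lip}^2\leq\eta_kG_0[v]\quad\text{for }v\in V^{(k)},
\qquad\text{where }\sum_kd_k^2\eta_k<\infty.
\end{equation}
Then
\begin{equation}
\liminf_{k\to\infty}\frac{I_\sigma(V^{(k)})}{2(\kappa_1+\dots+\kappa_{d_k})}
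\geq
\int_0^L\left(\frac{\abs{\omega}}{W(t)}\right)^{1/m}\der t.
\end{equation}
\end{proposition}

\begin{proof}
Let $0\leq\mu_1(t)\leq\dots\leq\mu_{d_k}(t)$ be the eigenvalues of $G_\sigma'(t)$ with respect to $G_\sigma(t)$ on~$V^{(k)}$.
Differentiating the determinant gives
\begin{equation}
\label{eq:trace}
I_\sigma(V^{(k)})=\int_0^L\sum_{j=1}^{d_k}\mu_j(t)\der t.
\end{equation}

Let~$\ell$ be the number of components of~$D_\infty$.
The condition $u|_{D_\infty}=0$ defines a subspace $V^{(k)}_0\subset V^{(k)}$ of codimension at most~$\ell$.
Let $\delta_k(t)$ be the least number such that $\abs{G_\sigma(t)-F(t)}\leq\delta_k(t)G_0$ on this subspace.
We apply lemma~\ref{lma:integral}(ii) to the sums and differences of the elements of a $G_0$-orthonormal basis.
By polarization and~\eqref{eq:eta} we get $\int_0^L\delta_k\leq Cd_k^2\eta_k$.
Hence $\delta_k(t)\to0$ for almost every~$t$.

Fix such a~$t$ for which lemma~\ref{lma:integral}(i) holds and lemma~\ref{lma:weyl} applies on~$\omega_t$.
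Since $G_0\leq G_\sigma(t)$, we have $F(t)\geq(1-\delta_k(t))G_\sigma(t)$ on~$V^{(k)}_0$.
Suppose $\mu_j(t)<2\lambda(1-\delta_k(t))$.
Then $G_\sigma'(t)-2\lambda F(t)$ is negative definite on a subspace of~$V^{(k)}_0$ of dimension at least $j-\ell$.
By lemma~\ref{lma:integral}(i) the map $v\mapsto u(\cdot,t)$ is injective on that subspace and
\begin{equation}
\label{eq:count}
j-\ell\leq\ind(\omega_t,S,\lambda^2a).
\end{equation}

Let $W_+>W(t)$ and $\lambda=(j/(c_mW_+))^{1/m}$.
By lemma~\ref{lma:weyl}, inequality~\eqref{eq:count} is false for $j\geq j_0$, where~$j_0$ depends on~$t$ and~$W_+$ but not on~$k$.
Therefore
\begin{equation}
\mu_j(t)\geq2(1-\delta_k(t))\left(\frac{j}{c_mW_+}\right)^{1/m}
\quad\text{for }j_0\leq j\leq d_k.
\end{equation}
We compare this with~\eqref{eq:kappa} and let $W_+\to W(t)$ to obtain
\begin{equation}
\liminf_{k\to\infty}\frac{\mu_1(t)+\dots+\mu_{d_k}(t)}{2(\kappa_1+\dots+\kappa_{d_k})}\geq\left(\frac{\abs{\omega}}{W(t)}\right)^{1/m}.
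\end{equation}
The claim follows from~\eqref{eq:trace} and Fatou's lemma.
\end{proof}

The upper bound concerns only the regular conductivity~$\gamma$.
For $\gamma=1$ it is immediate from the explicit solutions.
In general we use a matrix version of Almgren's frequency function, for which see~\cite{GL}.

\begin{proposition}[Upper bound for the indicator function]
\label{prop:upper}
If $V\subset V_N$ has dimension $d\geq1$, then
\begin{equation}
I_\gamma(V)\leq(2L+o(1))(\kappa_{N-d+1}+\dots+\kappa_N)
\end{equation}
as $N\to\infty$, uniformly in~$d$ and~$V$.
\end{proposition}

\begin{proof}
Write $G=G_\gamma$ and $b=\partial_t\log\gamma$, and let $(\cdot,\cdot)$ be the inner product of $L^2(\omega,\gamma(\cdot,t)\der x')$.
We identify quadratic forms with symmetric bilinear forms.
Put $H(t)[v]=(v,v)$ and $B(t)[v]=(bv,v)$.
Green's formula gives $G(t)[v,w]=(v,\partial_tw)$.
In particular~$H(t)$ is positive definite, because~$G(t)$ is, and
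\begin{equation}
\label{eq:H}
H'=2G+B.
\end{equation}
Thus $H'\geq-CH$, and so $H(t_1)\leq CH(t_2)$ for $0\leq t_1\leq t_2\leq L$.

We integrate the identity $\dive(\gamma\abs{\nabla v}^2e_n-2\gamma\partial_tv\nabla v)=\gamma b\abs{\nabla v}^2$ over~$\mathcal C_t$.
There are no lateral boundary terms, and we get
\begin{equation}
G'(t)[v]=2(\partial_tv,\partial_tv)+\int_{\mathcal C_t}\gamma b\abs{\nabla v}^2\der x.
\end{equation}
Given $\eps>0$, choose $b_\eps\in C_0^\infty(\omega\times(0,L))$ with $\abs{b-b_\eps}\leq\eps$.
Testing the equation with~$b_\eps v$ gives
\begin{equation}
\int_{\mathcal C_t}\gamma b_\eps\abs{\nabla v}^2\der x=(b_\eps v,\partial_tv)-\int_{\mathcal C_t}\gamma v\nabla b_\eps\cdot\nabla v\der x.
\end{equation}
The last integral is at most $\eps G(t)[v]+C_\eps H(t)[v]$ in absolute value.
Hence
\begin{equation}
\label{eq:G}
G'[v]\geq2(\partial_tv,\partial_tv)+(b_\eps v,\partial_tv)-2\eps G[v]-C_\eps H[v].
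\end{equation}

Let $\mathcal N(t)=\tr(H^{-1}G)$, with both forms restricted to~$V$.
At a given~$t$ choose an $H(t)$-orthonormal basis $v_1,\dots,v_d$ of~$V$.
On the hyperplane we can write $\partial_tv_i=\sum_jG_{ij}v_j+z_i$, where~$z_i$ is orthogonal to all the~$v_j$.
Since $G\geq0$, we have
\begin{equation}
\begin{split}
\sum_i(\partial_tv_i,\partial_tv_i)&=\tr G^2+\sum_i(z_i,z_i),\\
\sum_i(b_\eps v_i,\partial_tv_i)&\geq\tr(BG)-\eps\mathcal N+\sum_i(b_\eps v_i,z_i).
\end{split}
\end{equation}
By~\eqref{eq:H} we have $\mathcal N'=\tr G'-2\tr G^2-\tr(BG)$.
Now~\eqref{eq:G} gives
\begin{equation}
\mathcal N'\geq\sum_i\left(2(z_i,z_i)+(b_\eps v_i,z_i)\right)-3\eps\mathcal N-C_\eps d
\geq-3\eps\mathcal N-C_\eps d,
\end{equation}
where the constant may change from one occurrence to the next.
Consequently $\mathcal N(t)\leq e^{3\eps L}\mathcal N(L)+C_\eps d$ on $[0,L]$.

If $v(\cdot,L)=\sum f_j\phi_j$, then~$v$ has no more energy than $\sum f_je^{\kappa_j(t-L)}\phi_j$.
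Since $\gamma=1$ near $t=L$, this gives $G(L)[v]\leq\sum(\kappa_j+C)f_j^2$.
Writing $\Sigma=\kappa_{N-d+1}+\dots+\kappa_N$, we find $\mathcal N(L)\leq\Sigma+Cd$ and $G(L)\leq(\kappa_N+C)H(L)$.
Separation of variables in~$\mathcal C_0$ gives $G(0)\geq\kappa_1H(0)$.
By~\eqref{eq:H} we have $(\log\det H)'\leq2\mathcal N+Cd$, and altogether
\begin{equation}
I_\gamma(V)\leq2Le^{3\eps L}\Sigma+C_\eps d+d\log\frac{\kappa_N+C}{\kappa_1}.
\end{equation}
This proves the claim, since $\Sigma\geq cd\kappa_N$ by~\eqref{eq:kappa} and~$\eps$ is arbitrary.
\end{proof}

We can now prove the linear results.

\begin{proof}[Proof of theorem~\ref{thm:quantitative}]
Let $\tau>0$ be smaller than the left-hand side of~\eqref{eq:quantitative}.
Then $\alpha_k<\eps_k\coloneqq\exp(-\tau k^{1/m})$ for infinitely many~$k$, and we only consider these.
Take the cube~$\omega$ so large that we can fix a number~$\beta$ with
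\begin{equation}
\label{eq:beta}
\frac{(2L/\tau)^m}{c_m\abs{\omega}}<\beta<1.
\end{equation}
Put $N_k=\lceil k/\beta\rceil$ and $d_k=N_k-k$.
By the definition of~$\alpha_k$ there is a subspace $V^{(k)}\subset V_{N_k}$ of dimension~$d_k$ on which~\eqref{eq:alpha} holds with $\eps=\eps_k$.

Interior estimates and proposition~\ref{prop:upper} with $d=1$ give
\begin{equation}
\norm{v}_{\Lip}^2\leq CG_\gamma(L)[v]\leq Ce^{(2L+o(1))\kappa_{N_k}}G_0[v]
\quad\text{for }v\in V_{N_k}.
\end{equation}
By~\eqref{eq:kappa} and~\eqref{eq:beta}, the ratio $2L\kappa_{N_k}/(\tau k^{1/m})$ has a limit smaller than~$1$.
Hence~\eqref{eq:eta} holds with $\eta_k=C\exp(-ck^{1/m})$ for some $c>0$.

From~\eqref{eq:top} we now get $G_\sigma(L)\leq(1+\eta_k)G_\gamma(L)$ on~$V^{(k)}$, and so
\begin{equation}
I_\sigma(V^{(k)})\leq I_\gamma(V^{(k)})+d_k\eta_k.
\end{equation}
The ratio of $\kappa_1+\dots+\kappa_{N_k}$ to $\kappa_1+\dots+\kappa_{d_k}$ tends to $(1-\beta)^{-n/m}$.
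Propositions~\ref{prop:lower} and~\ref{prop:upper} therefore yield
\begin{equation}
\frac1L\int_0^L\left(\frac{\abs{\omega}}{W(t)}\right)^{1/m}\der t\leq(1-\beta)^{-n/m}.
\end{equation}
By Jensen's inequality and~\eqref{eq:W},
\begin{equation}
1-\frac{\Delta}{L\abs{\omega}}\geq(1-\beta)^n\geq1-n\beta.
\end{equation}
We let~$\beta$ decrease to its lower bound in~\eqref{eq:beta} and obtain $\Delta\leq nL(2L/\tau)^m/c_m$.
Solving for~$\tau$ and letting $L\to L_\rho$ gives~\eqref{eq:quantitative}.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:no-cloak}]
All the numbers~$\alpha_k$ vanish, so theorem~\ref{thm:quantitative} forces $\Delta\leq0$.
Since~$\sigma$ is scalar, $\Delta=\abs{Z}$ for every hidden set~$Z$.
In particular the open set~$D$ is empty.
The same holds for~$\tilde\sigma$.
If the two conductivities are ordered, the set where they differ is hidden for the larger one by lemma~\ref{lma:hidden}, so it has measure zero.
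\end{proof}

\begin{proof}[Proof of corollary~\ref{cor:anisotropy}]
Let $T=A_0^{-1/2}$.
The change of variables $y=Tx$ replaces a conductivity~$A$ by $TAT/\det T$.
It preserves admissibility, hidden sets and equality of DN maps, and it makes~$A_0$ scalar.
Moreover
\begin{equation}
K(TAT/\det T,T^{-1}\rho)\der y=K(A,\rho)\der x.
\end{equation}
So it is enough to prove~\eqref{eq:volume} for scalar~$A_0$ and $\abs{\rho}=1$, where it is the inequality $\Delta\leq0$.

For~(i) we note that $K(\sigma,\rho)\leq\Theta^{(n-1)/2}$ for unit vectors~$\rho$.
For~(ii) let~$\rho$ be a unit eigenvector for the largest eigenvalue of~$A_0$.
Then~\eqref{eq:volume} gives $K(A_0,\rho)\leq1$, which is possible only if all the eigenvalues are equal.
\end{proof}

\section{The direct problem}
\label{sec:direct}

Here we prove the facts about the direct problem that were used above.
For conductivities bounded away from zero and infinity outside~$D$, existence and monotonicity of the minimal energy are contained in~\cite[section~3]{BIK}.

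\subsection{Well-posedness}

\begin{proof}[Proof of proposition~\ref{prop:direct}]
Multiplying~$f$ by a smooth function that vanishes near~$\bar D$ and equals~$1$ near~$\partial\Omega$, we see that $X_\sigma\cap(f+W^{1,1}_0(\Omega))$ is not empty.

Let $\varphi\in X_\sigma\cap W^{1,1}_0(\Omega)$.
The Poincar\'e inequality on the connected Lipschitz set $\Omega\setminus\bar D_0$ and the integrability of~$\sigma^{-1}$ give
\begin{equation}
\norm{\varphi}_{W^{1,1}(\Omega\setminus\bar D_0)}
\leq C\norm{\nabla\varphi}_{L^1(\Omega\setminus D)}
\leq CE_\sigma(\varphi)^{1/2}.
\end{equation}
Every function in $W^{1,1}(\Omega\setminus\bar D_0)$ can be extended into~$D_0$.
It follows that $X_\sigma\cap W^{1,1}_0(\Omega)$, modulo functions that vanish outside~$D_0$, is a Hilbert space with norm~$E_\sigma^{1/2}$.
Orthogonal projection gives a minimizer~$u_f$ which is unique and linear in~$f$ outside~$D_0$.
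It is orthogonal to this Hilbert space, so~\eqref{eq:dn} does not depend on~$\bar g$.
\end{proof}

\subsection{The weak Dirichlet-to-Neumann map}

The next lemma connects hidden sets with the usual requirement that a cloak should work for different contents.

\begin{lemma}
\label{lma:hidden}
Let~$\sigma_1$ and~$\sigma_2$ be admissible with the same sets~$D_0$ and~$D_\infty$.
Suppose $\sigma_1\leq\sigma_2$ and $\Lambda_{\sigma_1}=\Lambda_{\sigma_2}$.
Then the union of~$D$ and the set where $\sigma_2-\sigma_1$ is positive definite is hidden for~$\sigma_2$.
\end{lemma}

\begin{proof}
Let~$u$ be the minimizer for~$\sigma_2$ with boundary values~$f$.
Then
\begin{equation}
\ip{\Lambda_{\sigma_1}f}{f}\leq E_{\sigma_1}(u)\leq E_{\sigma_2}(u)=\ip{\Lambda_{\sigma_2}f}{f}.
\end{equation}
Equality holds throughout, so $(\sigma_2-\sigma_1)\nabla u\cdot\nabla u=0$ almost everywhere in $\Omega\setminus D$.
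\end{proof}

\section{Rigidity for the $p$-Calder\'on problem}
\label{sec:p}

In this section~$\sigma$ is as in theorem~\ref{thm:p} and $\Lambda_{\sigma,p}=\Lambda_{1,p}$.
We set $\sigma=1$ outside~$\Omega$.

Let~$\Omega'$ be a ball containing~$\bar\Omega$.
Any function on~$\Omega'$ can be replaced inside~$\Omega$ by a minimizer with the same boundary values.
By~\eqref{eq:dn-p}, the minimal energies for~$\sigma$ and for~$1$ on~$\Omega'$ therefore agree for all boundary values.
Let~$u$ be the minimizer for~$\sigma$ in~$\Omega$ with boundary values~$x_1$, extended by~$x_1$.
Its energy in~$\Omega'$ equals that of~$x_1$, so it is a minimizer there.
Thus~$u$ solves~\eqref{eq:pde} in all of~$\R^n$.

We will linearize the equation at~$u$, as is done for smooth conductivities in~\cite{CF}.
In our case~$\abs{\nabla u}$ is not known to be bounded from above or below.
The following lemma is a substitute for such bounds, and it is the only place where the smallness of~$\eps$ is needed.

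\begin{lemma}
\label{lma:weight}
If $\eps=\eps(n,p,M)$ is small enough, then $\nabla u\neq0$ almost everywhere, $w=\abs{\nabla u}^{p-2}$ is a Muckenhoupt~$A_2$ weight, and $w,w^{-1}\in L^n_{\mathrm{loc}}(\R^n)$.
\end{lemma}

\begin{proof}
We use a Campanato type iteration.
Write $\norm{\cdot}_B=(\fint_B\abs{\cdot}^p)^{1/p}$, and call a ball~$B$ \emph{$\delta$-flat} if $\norm{\nabla u-\xi}_B\leq\delta\abs{\xi}$ for some $\xi\neq0$.
We claim that there are $\delta_0,\vartheta\in(0,1/8)$, depending on~$n$ and~$p$, such that the following holds for $\delta\leq\delta_0$ and $\eps\leq\eps(n,p,M,\delta)$: if $B(x,R)$ is $\delta$-flat, then so is $B(x,\vartheta R)$.

By scaling we may assume that the ball is $B_2=B(0,2)$ and $\abs{\xi}=1$.
Let~$h$ be the $p$-harmonic function in~$B_1$ with $h-u\in W^{1,p}_0(B_1)$, and let~$\bar\sigma$ be the mean of~$\sigma$ over~$B_1$.
With $\mathcal A(\xi)=\abs{\xi}^{p-2}\xi$ we have
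\begin{equation}
\bar\sigma\int_{B_1}(\mathcal A(\nabla u)-\mathcal A(\nabla h))\cdot\nabla(u-h)
=\int_{B_1}(\bar\sigma-\sigma)\mathcal A(\nabla u)\cdot\nabla(u-h).
\end{equation}
By the Meyers--Elcrat estimate~\cite{ME}, the field~$\nabla u$ is bounded in $L^{p_1}(B_1)$ for some $p_1>p$, with constants depending on~$n$, $p$ and~$M$.
The function $\sigma-\bar\sigma$ is bounded and its $L^1(B_1)$ norm is at most~$C\eps$.
H\"older's inequality and the monotonicity of~$\mathcal A$ therefore give $\norm{\nabla u-\nabla h}_{B_1}\leq\eta(\eps)$, where $\eta(\eps)\to0$ as $\eps\to0$.
For small~$\eps$ it follows that $\norm{\nabla h-\xi}_{B_1}\leq C\delta$ with $C=C(n,p)$.

The interior $C^{1,\alpha}$ estimate for $p$-harmonic functions~\cite{Tolksdorf} bounds~$\nabla h$ in $C^\alpha(B_{3/4})$.
Hence $\abs{\nabla h-\xi}\leq1/2$ in~$B_{1/2}$ if~$\delta_0$ is small.
In this ball $h-\xi\cdot x$ solves a linear equation in divergence form with the coefficient $\int_0^1D\mathcal A(\xi+t(\nabla h-\xi))\der t$, which is uniformly elliptic and bounded in~$C^\alpha$.
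Schauder estimates give $\norm{\nabla h-\xi}_{C^\alpha(B_{1/4})}\leq C\delta$.
The vector $\tilde\xi=\nabla h(0)$ thus satisfies $\lvert\tilde\xi\rvert\geq1/2$ and
\begin{equation}
\lVert\nabla u-\tilde\xi\rVert_{B_{2\vartheta}}\leq C\vartheta^\alpha\delta+C\vartheta^{-n/p}\eta(\eps).
\end{equation}
We choose first~$\vartheta$ and then~$\eps$ so that this is at most $\delta/2$, which proves the claim.

Since $\nabla u-e_1$ has compact support, all sufficiently large balls are $\delta$-flat.
By the claim, every ball is $\delta$-flat.
The set $\{\nabla u=0\}$ then fills at most a fraction~$\delta^p$ of any ball, so it has measure zero.

For small~$\delta$, Chebyshev's inequality shows that on every cube $\log\abs{\nabla u}$ stays within~$C\delta$ of a constant outside a quarter of the volume.
The John--Str\"omberg lemma~\cite{Stromberg} says that this implies $\norm{\log\abs{\nabla u}}_{\BMO}\leq C\delta$.
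For small $\delta=\delta(n,p)$ the assertions about~$w$ now follow from the John--Nirenberg inequality.
\end{proof}

We define
\begin{equation}
\nu=\frac{\nabla u}{\abs{\nabla u}},\qquad
A=\sigma w\,(I+(p-2)\nu\otimes\nu),\qquad
A_0=I+(p-2)e_1\otimes e_1.
\end{equation}
By lemma~\ref{lma:weight}, the matrix~$A$ is an admissible conductivity on~$\Omega'$ with $D=\emptyset$ and $r=s=n$.
It equals~$A_0$ outside~$\bar\Omega$.

\begin{lemma}
\label{lma:linearization}
The linear DN maps on~$\Omega'$ satisfy $\Lambda_A=\Lambda_{A_0}$.
\end{lemma}

\begin{proof}
Fix $g\in W^{1,\infty}(\Omega')$.
For $0<\tau\leq1$ define the convex functions
\begin{equation}
\Phi_\tau(x,\zeta)=\frac{\sigma}{\tau^2}\left(\abs{\nabla u+\tau\zeta}^p-\abs{\nabla u}^p-p\tau\mathcal A(\nabla u)\cdot\zeta\right).
\end{equation}
They are comparable to $(\abs{\nabla u}+\tau\abs{\zeta})^{p-2}\abs{\zeta}^2$, and they tend to $\frac p2A\zeta\cdot\zeta$ as $\tau\to0$.
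Let~$Q_\tau$ be the minimum of $\int_{\Omega'}\Phi_\tau(x,\nabla v)$ over $v\in g+W^{1,p}_0(\Omega')$, attained at~$v_\tau$.
Then~$\tau^2Q_\tau$ is the minimal energy for the boundary values $x_1+\tau g$, minus $\abs{\Omega'}+p\tau\int_{\Omega'}\partial_1g$.
It is therefore the same for~$\sigma$ and for~$1$.
It remains to show that
\begin{equation}
\label{eq:second}
\lim_{\tau\to0}Q_\tau=\frac p2\ip{\Lambda_Ag}{g},
\end{equation}
since the same argument applies to the conductivity~$1$, and the lemma then follows by polarization.

For $v\in g+C_0^\infty(\Omega')$ we have $\Phi_\tau(x,\nabla v)\leq C(w+1)$.
Dominated convergence gives $\limsup Q_\tau\leq\frac p2E_A(v)$.
Now $C_0^\infty(\Omega')$ is dense in $X_A\cap W^{1,1}_0(\Omega')$ with respect to the energy.
Indeed, $w=1$ near~$\partial\Omega'$, and in the interior mollifications converge in $L^2(w\der x)$ because $w\in A_2$~\cite{Muckenhoupt}.
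This proves the upper bound in~\eqref{eq:second}.

For the lower bound we note that~$Q_\tau$ is bounded.
If $p>2$, then $\int w\abs{\nabla v_\tau}^2$ is bounded, and so~$\nabla v_\tau$ is bounded in $L^{2n/(n+1)}$.
If $p<2$, H\"older's inequality gives
\begin{equation}
\int_{\Omega'}\abs{\nabla v_\tau}^p\leq CQ_\tau^{p/2}\left(\int_{\Omega'}(\abs{\nabla u}+\tau\abs{\nabla v_\tau})^p\right)^{1-p/2}\leq C,
\end{equation}
because $u+\tau v_\tau$ has bounded energy.
In both cases we can choose a sequence $\tau\to0$ along which~$Q_\tau$ tends to its lower limit and~$v_\tau$ converges weakly in~$W^{1,p_2}$, for some $p_2>1$, to a function $v\in g+W^{1,1}_0(\Omega')$.

Let~$\Omega_j$ be the set where $1/j\leq\abs{\nabla u}\leq j$ and $\abs{\nabla v}\leq j$, and put $Y=1_{\Omega_j}\nabla v$.
Convexity gives
\begin{equation}
\Phi_\tau(x,\nabla v_\tau)\geq\Phi_\tau(x,Y)+\nabla_\zeta\Phi_\tau(x,Y)\cdot(\nabla v_\tau-Y).
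\end{equation}
The functions $\Phi_\tau(x,Y)$ and $\nabla_\zeta\Phi_\tau(x,Y)$ converge uniformly to $\frac p2AY\cdot Y$ and~$pAY$.
Hence $\liminf Q_\tau\geq\frac p2\int_{\Omega_j}A\nabla v\cdot\nabla v$.
Letting $j\to\infty$ we find that $v\in X_A$ and $\liminf Q_\tau\geq\frac p2E_A(v)\geq\frac p2\ip{\Lambda_Ag}{g}$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:p}]
The function~$K$ does not change when its matrix is multiplied by a positive scalar.
For unit vectors~$\rho$ we therefore have
\begin{equation}
K(A,\rho)=\frac{(1+(p-2)(\nu\cdot\rho)^2)^{n/2}}{\sqrt{p-1}}.
\end{equation}
By lemma~\ref{lma:linearization} we can apply corollary~\ref{cor:anisotropy} on~$\Omega'$ with $Z=\emptyset$.
It gives
\begin{equation}
\label{eq:direction}
\fint_{\Omega'}\left(1+(p-2)(\nu\cdot\rho)^2\right)^{n/2}\der x\geq\left(1+(p-2)\rho_1^2\right)^{n/2}.
\end{equation}
If $p>2$ we take $\rho=e_1$, and if $p<2$ we take $\rho=e_2,\dots,e_n$.
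In each case the right-hand side of~\eqref{eq:direction} is the largest possible value of the integrand.
So the integrand takes this value almost everywhere, which means that $\nu=\pm e_1$.

Thus $\partial_ju=0$ in~$\R^n$ for $j\geq2$.
Since $u-x_1$ has compact support, $u=x_1$.
Equation~\eqref{eq:pde} now reads $\partial_1\sigma=0$ in~$\R^n$.
As $\sigma=1$ outside~$\Omega$, we conclude that $\sigma=1$ almost everywhere.
\end{proof}

\end{document}
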